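\documentclass[a4paper,11pt,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,titlesec}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}

\setlist[enumerate]{topsep=2pt,itemsep=1pt,label=\textup{(\roman*)}}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\itshape}{\textup{\bfseries\thesubsection.}}{.5em}{}
\titleformat{\subsubsection}[runin]{\normalfont\itshape}{\textup{\bfseries\thesubsubsection.}}{.5em}{}
\titlespacing*{\subsection}{0pt}{\topsep}{.5em}
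\titlespacing*{\subsubsection}{0pt}{\topsep}{.5em}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Ru}{\mathrm{R}_{\mathrm u}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
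\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\begin{center}
\textbf{\Large Homotheties in the \'etale cohomology of arbitrary varieties}
\bigskip

{\large (with an application to congruences between local systems)}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.5cm}

{\small
\begin{quote}
\textbf{Abstract.} We prove that the Galois image on the $\ell$-adic cohomology of any variety over a finitely generated field of characteristic~$0$ contains a group of homotheties whose index is bounded independently of~$\ell$. This extends a theorem of Serre on abelian varieties to all degrees, where only conditional bounds were known. We also prove that the index equals~$1$ for a set of primes of density~$1$; for abelian varieties this is Lang's conjecture at those primes. Both results rest on the fact that, over a number field, the Galois image contains up to bounded index the integral points of a maximal torus of its Zariski closure. No semisimplicity is assumed. As an application, Litt's analogue of the Frey--Mazur conjecture for local systems on curves becomes uniform in~$\ell$.
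\end{quote}
}

\section*{Introduction}

\noindent
Consider a separated scheme $X$ of finite type over a finitely generated extension $k$ of~$\Q$. For each prime~$\ell$ the spaces $\HH^i(X_{\bar k},\Q_\ell)$ carry an action of $\Gal(\bar k/k)$ and a weight filtration~$W$. We say that $\sigma\in\Gal(\bar k/k)$ \emph{acts as the homothety} $a\in\Z_\ell^\times$ if it acts on $\gr^W_j\HH^i(X_{\bar k},\Q_\ell)$ as multiplication by~$a^j$, for all $i$ and~$j$. When $X$ is smooth and proper, this means that $\sigma$ is the scalar $a^i$ on~$\HH^i$. The units $a$ that occur form a subgroup of~$\Z_\ell^\times$, and we write $c_\ell(X)$ for its index.

By a theorem of Bogomolov~\cite{Bog}, $c_\ell(X)$ is finite. For an abelian variety, Serre~\cite{SerreIV} proved that it is bounded as a function of~$\ell$. In higher degree, boundedness is predicted by Serre's conjectures on motivic Galois representations~\cite{SerreMot}. The problem also arises in the work of Litt~\cite{Litt}, who points out that the indices he needs can be bounded under the Tate conjecture, but that no unconditional estimate is known. We prove boundedness in general.
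\medskip

\noindent
\textbf{Theorem A.} \emph{The index $c_\ell(X)$ is bounded independently of~$\ell$. More precisely, there is an integer $c\geq 1$ such that for every $(a_\ell)\in\prod_\ell\Z_\ell^\times$ some element of $\Gal(\bar k/k)$ acts as the homothety~$a_\ell^c$ for all $\ell$ simultaneously.}
\medskip

\noindent
For an abelian variety, a conjecture of Lang~\cite{Lang} asserts that $c_\ell(X)=1$ for all large~$\ell$. Wintenberger~\cite{Win} proved this in dimension at most~$4$, and for abelian varieties that satisfy the Mumford--Tate conjecture. We do not settle Lang's conjecture, but we prove that its conclusion holds for most primes, and for every~$X$.
\medskip

\noindent
\textbf{Theorem B.} \emph{We have $c_\ell(X)=1$ for all $\ell$ outside a set of primes of natural density~$0$.}
\medskip

\noindent
Theorems A and~B (Corollaries~\ref{cor:A} and~\ref{cor:B} below) also hold for cohomology with compact supports. They depend on the following result, which is Theorem~\ref{thm:torus}.
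\medskip

\noindent
\textbf{Theorem C.} \emph{Let $X$ be smooth and projective over a number field, and let $\Gamma_\ell$ be the Galois image on $\bigoplus_i\HH^i(X_{\bar k},\Q_\ell)$. For all large~$\ell$, the Zariski closure of\/ $\Gamma_\ell$ has a maximal torus $T$ with good reduction such that $\bigl[T(\Z_\ell):T(\Z_\ell)\cap\Gamma_\ell\bigr]$ is bounded independently of~$\ell$.}
\medskip

\noindent
One expects $\Gamma_\ell$ to have bounded index in the integral points of its whole Zariski closure. This is known in degree~$1$ (\cite{SerreIV}, \cite{Win}, \cite{CM}). In higher degree there are results of Larsen~\cite{Larsen} and Hui--Larsen~\cite{HL} on the maximal semisimple quotient, but these do not concern the centre. Theorem~C proves the part of the expectation that concerns a maximal torus. It says nothing about root groups.

The proof of Theorem~C is given in Section~\ref{sec:tori}. Its starting point is Hui's description of the image modulo~$\ell$ (\cite{Hui15}, \cite{Hui23}), which provides the elements of finite order in $T(\Z_\ell)\cap\Gamma_\ell$. To obtain the elements congruent to~$1$ modulo~$\ell$ we treat the derived group, the abelian quotient and the unipotent radical in turn, as is done in~\cite{CM} for degree~$1$. If the representations were known to be semisimple, the first two steps would suffice. As it is, a central element might occur in $\Gamma_\ell$ only when multiplied by a unipotent element. We show that in this case a wildly ramified character of exponent~$\ell$ would be a quotient of two polynomials of bounded degree in the matrix entries, and that Fontaine--Laffaille theory forbids this. (For an earlier use of that theory to control integral monodromy, see~\cite{Win}.)

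Theorem~B is proved in Section~\ref{sec:density}. Following Serre and Larsen--Pink~\cite{LP}, we apply Chebotarev's theorem to the coefficient prime in number fields attached to Frobenius tori. The new point is that the Galois groups of the Kummer extensions defined by Frobenius elements contain homotheties, as a consequence of purity.

In Section~\ref{sec:Litt} we return to Litt's problem.
\medskip

\noindent
\textbf{Theorem D.} \emph{Let $\cC$ be a smooth, geometrically connected curve over~$k$, and let $f\colon Y\to\cC$ be smooth and projective. There is an $\ell_0$ with the following property. Let $\ell\geq\ell_0$, and let $\rho$ be an irreducible constituent of $R^if_*\overline{\Q}_\ell$ on~$\cC_{\bar k}$. Then every semisimple arithmetic representation of $\pi_1(\cC_{\bar k})$ of the same dimension whose trace is congruent to that of $\rho$ modulo~$\ell$ is isomorphic to~$\rho$.}
\medskip

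\noindent
For $\rho$ with finite image this is due to Litt~\cite{Litt}, who obtained the general case assuming the Tate conjecture.

\subsection*{Notation and conventions.}
The symbol $\ell\gg0$ means that $\ell$ exceeds a constant depending only on the variety and its ground field. We write $\Ru G$ for the unipotent radical of an algebraic group~$G$, and $X^*(T)$, $X_*(T)$ for the groups of geometric characters and cocharacters of a torus~$T$. For a finite place $v$ of a number field, $q_v$ is the order of the residue field and $\Fr_v$ is a geometric Frobenius element. The cyclotomic character has Hodge--Tate weight~$-1$.

\section{Maximal tori in Galois images}\label{sec:tori}

\subsection{Notation.}\label{ssec:notation}
Let $X$ be a smooth projective scheme over a number field~$K$, not necessarily connected, of dimension at most~$d$. Put
\[
V_\ell=\bigoplus_i\HH^i(X_{\bar K},\Q_\ell),\qquad n=\dim V_\ell,
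\]
and let $H_\ell\subset V_\ell$ be the image of the cohomology with coefficients in~$\Z_\ell$. We write $\rho_\ell$ for the Galois representation on~$H_\ell$, $\Gamma_\ell$ for its image, and $G_\ell\subset\GL(V_\ell)$ for the Zariski closure of~$\Gamma_\ell$. The weight cocharacter $w$ is defined by letting $w(a)$ act as $a^i$ in degree~$i$.

Choose a Jordan--H\"older filtration of the Galois module $H_\ell/\ell H_\ell$, and let $\bar H_\ell$ be the associated graded. This gives a representation $\bar\rho_\ell$ with image $\bar\Gamma_\ell\subset\GL(\bar H_\ell)$. The kernel $\Gamma^1_\ell$ of $\Gamma_\ell\to\bar\Gamma_\ell$ is a pro-$\ell$ group.

\begin{theorem}\label{thm:torus}
There is a constant $C$ such that for $\ell\gg0$ some maximal torus of $G_\ell$ extends to a torus $T\subset\GL(H_\ell)$ over~$\Z_\ell$ with the following properties: $\Gamma_\ell$ contains the kernel of $T(\Z_\ell)\to T(\F_\ell)$, and $\bigl[T(\Z_\ell):T(\Z_\ell)\cap\Gamma_\ell\bigr]\leq C$.
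\end{theorem}

The proof ends in~\ref{ssec:unip}. We are free to replace $K$ by a finite extension, since this shrinks $\Gamma_\ell$ and does not change the identity component of~$G_\ell$.

\subsection{Known results.}\label{ssec:known}
We use the following four facts.

(a) (Deligne~\cite{WeilI}.) For $v$ outside a finite set~$\Sigma$ and $v\nmid\ell$, the representation $\rho_\ell$ is unramified at~$v$. The characteristic polynomial of $\Fr_v$ on $\HH^i$ lies in $\Z[x]$ and is independent of~$\ell$, and its complex roots have absolute value~$q_v^{i/2}$. In particular $w$ satisfies every multiplicative relation between the eigenvalues of~$\Fr_v$. So $w$ is a central cocharacter of~$G_\ell$, and factors through every maximal torus.

(b) (Faltings~\cite{Faltings}.) At the places above~$\ell$, the representation $V_\ell$ is de Rham, with Hodge--Tate weights in $[0,d]$. For $\ell\gg0$ it is crystalline at these places, and they are unramified over~$\Q$.

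(c) (Serre, \cite{SerreIV}, no.~133, and~\cite{SerreInd}.) After a finite extension of~$K$, all $G_\ell$ are connected and $\Gal(\bar K/K)\to\prod_\ell\Gamma_\ell$ is surjective.

(d) (Hui.) After a finite extension of~$K$ there exist a constant~$C$, a subtorus $\TT\subset\Gm^n$ over~$\Z$, and for $\ell\gg0$ a connected reductive group $\bar G_\ell\subset\GL(\bar H_\ell)$ over~$\F_\ell$, such that:
\begin{enumerate}
\item $\bar\Gamma_\ell$ is a subgroup of $\bar G_\ell(\F_\ell)$ of index at most~$C$;
\item over algebraic closures, the maximal tori of $G_\ell$ and of $\bar G_\ell$ are conjugate to~$\TT$, and the groups $G_\ell/\Ru G_\ell$ and $\bar G_\ell$ have the same semisimple rank;
\item the derived group of $\bar G_\ell$ is the group attached to $\bar\Gamma_\ell$ by Nori~\cite{Nori}, so that its Lie algebra is spanned by the logarithms of the unipotent elements of~$\bar\Gamma_\ell$.
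\end{enumerate}
For a single $\HH^i$ see \cite{Hui15}, Theorem~A and Sections~2--3. The version in~\cite{Hui23}, recalled in \cite{DH}, Section~2, applies to any compatible system with bounded tame inertia weights that is potentially semistable uniformly in~$\ell$. It therefore covers the direct sum~$V_\ell$. These references deal with the semisimplification of~$V_\ell$, whose monodromy group is $G_\ell/\Ru G_\ell$.

Connectedness and (d) persist under finite extension, with a larger~$C$ and the same filtration on $H_\ell/\ell H_\ell$. So we may assume that (c) and~(d) hold over~$K$. Until the end of~\ref{ssec:unip} we take $\ell\gg0$ and drop the index~$\ell$.

\subsection{Regular elements.}
Choose $N\geq4$ such that $\TT$ is defined by equations $\prod x_j^{a_j}=1$ with $\sum|a_j|\leq N$. A torus $T\subset\GL_n$ over a field is \emph{admissible} if it is geometrically conjugate to~$\TT$. A character of $T$ is \emph{short} if it is a sum of at most $N$ terms~$\pm\chi$, where $\chi$ runs through the weights of~$T$. An element $t\in T$ is \emph{regular} if no non-trivial short character takes the value~$1$ at~$t$.

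\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item A regular element $t$ of an admissible torus $T$ lies in no other admissible torus, and its eigenspaces are the weight spaces of~$T$. We may therefore write $T=T(t)$, and regularity of a semisimple matrix depends only on its characteristic polynomial.
\item Let $p$ be the characteristic polynomial of an element of\/~$\Gamma$, and suppose that $p\bmod\ell$ is regular. Let $g$ and $\bar g$ be semisimple matrices over $\Q_\ell$ and~$\F_\ell$ with characteristic polynomials $p$ and $p\bmod\ell$. Then $g$ is regular, the algebra $\Z_\ell[g]$ is \'etale, and $T(g)$ extends to a subtorus of its unit group. The map $g\mapsto\bar g$ identifies the special fibre of this torus with~$T(\bar g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Differences of weights are short, so the eigenspaces of $t$ are the weight spaces of~$T$. Let $T'$ be another admissible torus containing~$t$. Its weight spaces refine those of~$T$ and are equal to them in number, so they are the same. Inside the torus of all transformations that are scalar on these spaces, $T'$ is defined by short equations. These hold at~$t$, hence on~$T$. So $T\subset T'$, and the two tori have the same dimension.

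(ii) Since $G$ is connected, the roots of $p$ can be ordered to form a point $x$ of~$\TT$ with unit coordinates. By~(i), the reduction of $x$ is a regular point of~$\TT$. So $x$ and its reduction satisfy the same short relations, namely those that hold on~$\TT$. In particular distinct roots of $p$ are distinct modulo~$\ell$. The short relations now define the required subtorus.
\end{proof}

\begin{lemma}\label{lem:count}
There is a $\delta>0$, independent of~$\ell$, with the following property. Let $\bar T\subset\bar G$ be a maximal torus over~$\F_\ell$, and let $\bar T'$ be either $\bar T$ or the connected centre $\bar Z$ of~$\bar G$. If a short character $\chi$ is non-trivial on~$\bar T'$, it takes at least $\delta\ell$ values on~$\bar T'(\F_\ell)$. Consequently, for fixed $m$ and $\ell\gg0$, every coset of a subgroup of index at most $m$ in $\bar T(\F_\ell)$ contains a regular element.
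\end{lemma}

\begin{proof}
The lattice $X^*(\bar T')$ is a quotient of~$\Z^n$. Only finitely many quotients occur, because the roots of $\bar G$ are differences of weights. Give $X^*(\bar T')\otimes\mathbb{R}$ the quotient Euclidean norm. The Frobenius endomorphism acts on it as~$\ell\varphi$, where $\varphi$ is induced by a permutation of the weights and is an isometry. If $r\chi$ is trivial on $\bar T'(\F_\ell)$ with $r\geq1$, then $r\chi=(\ell\varphi-1)\chi'$ for some non-zero $\chi'\in X^*(\bar T')$. Hence $r\,|\chi|\geq(\ell-1)\,|\chi'|$, which proves the first assertion. For the second, the non-regular elements lie in a bounded number of subgroups, each of index at least~$\delta\ell$.
\end{proof}

\subsection{Frames.}\label{ssec:frames}
Let $\bar T\subset\bar G$ be a maximal torus over~$\F_\ell$, and put $\bar S=\bar T(\F_\ell)\cap\bar\Gamma$. This group has order prime to~$\ell$. By the Schur--Zassenhaus theorem it lifts isomorphically to a subgroup $S\subset\Gamma$. Moreover, every finite subgroup of $\Gamma$ of order prime to~$\ell$ that maps into $\bar S$ is conjugate under $\Gamma^1$ to a subgroup of~$S$.

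By Lemma~\ref{lem:count}, some $s\in S$ has regular image in~$\bar S$. By Lemma~\ref{lem:regular}, $T=T(s)$ is a maximal torus of~$G$ and extends to a torus in $\GL(H)$ with special fibre~$\bar T$. We identify $X^*(T)$ with $X^*(\bar T)$. The centralizer of $s$ in $G$ is that of~$T$, so it is a Cartan subgroup $T\times U_0$ with $U_0\subset\Ru G$. It follows that $S\subset T(\Z_\ell)$. We call $(S,T)$ a \emph{frame}. Since $\bar S$ has index at most $C$ in $\bar T(\F_\ell)$, Theorem~\ref{thm:torus} will follow once we know that $\Gamma$ contains the kernel of $T(\Z_\ell)\to T(\F_\ell)$.

Let $F/\Q_\ell$ be the unramified extension of degree $n!\,[K:\Q]!$, with ring of integers~$\cO$ and residue field~$\F$. It splits $T$ and contains all conjugates of~$K$. Put
\[
\fg=\Lie(G)\otimes F,\qquad \ft=X_*(T)\otimes\cO\subset\fg,\qquad \fu_0=\Lie(U_0)\otimes F.
\]
As $N\geq4$, distinct weights of $T$ on $\fg$ take values at $s$ that are distinct modulo~$\ell$. So every $\cO$-submodule $\fa\subset\fg$ stable under $S$ is the direct sum of its weight components~$\fa_\alpha$, and is stable under $\ad(\ft)$. In weight~$0$ we have $\fg_0=\ft_F\oplus\fu_0$, with $\ft_F$ central.

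Fix once and for all a lift $S_Z\subset\Gamma$ of $\bar Z(\F_\ell)\cap\bar\Gamma$. From now on we only use frames with $S\supset S_Z$; every $\bar T$ gives rise to such a frame. Put
\[
\fz=X_*(\bar Z)\otimes\cO\subset\ft .
\]
\emph{The submodule $\fz\subset\fg$ does not depend on the frame.} Indeed, by Lemma~\ref{lem:count}, distinct weights of $\bar Z$ remain distinct on $\bar Z(\F_\ell)\cap\bar\Gamma$. So the isotypic components of $S_Z$ in $H\otimes\cO$ are indexed by the weights $\chi$ of~$\bar Z$, and $\nu\in X_*(\bar Z)$ acts on the component of $\chi$ as the scalar $\langle\chi,\nu\rangle$.

\subsection{Logarithms.}\label{ssec:log}
Let $P\subset\Gamma$ be a closed pro-$\ell$ subgroup. In a suitable basis of~$H$ it lies in $1+\fI$, where $\fI$ is the set of matrices that are strictly upper triangular modulo~$\ell$. For $\ell\gg0$, the logarithm and the exponential are inverse bijections between $1+\fI$ and~$\fI$. The group $P$ is torsion-free and has dimension at most $n^2<\ell$. By \cite{GSK}, Theorem~A, it is saturable in the sense of Lazard. The limit formulas for the sum and the bracket in a saturable group then show that $\log(P)$ is a Lie algebra over~$\Z_\ell$. We write $\fL(P)=\log(P)\otimes\cO\subset\fg$ and $\fL=\fL(\Gamma^1)$. In these terms, what we have to prove is
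\begin{equation}\label{eq:goal}
\ell\,\ft\subset\fL .
\end{equation}

For the next lemma, fix a frame and a total ordering of the group~$X^*(T)$. For $\fa\subset\fg$ stable under~$S$, let $\fa_+$ and $\fa_-$ be the sums of the $\fa_\alpha$ with $\alpha>0$ and $\alpha<0$.

\begin{lemma}\label{lem:bigcell}
Let $\fa\subset\fg\cap(\fI\otimes\cO)$ be an $\cO$-Lie algebra stable under~$S$. Then $\exp(\fa)$ is a group, and
\[
\exp(\fa)=\exp(\fa_-)\cdot\exp(\fa_0)\cdot\exp(\fa_+).
\]
If $\psi\colon\fa\to\F$ is a linear form that vanishes on $[\fa,\fa]$, then $\psi\circ\log$ is a homomorphism on $\exp(\fa)$.
\end{lemma}

\begin{proof}
Put $\fa^1=\fa$ and $\fa^{j+1}=[\fa,\fa^j]$. The elements of $\fa$ act nilpotently on $\fa^j/\ell\fa^j$, so Engel's theorem gives $\fa^{j+n^2}\subset\ell\fa^j$. The term of degree $m$ of the Hausdorff series becomes $\ell$-integral after multiplication by $\ell^{\lfloor(m-1)/(\ell-1)\rfloor}$ (\cite{Bourbaki}, Chapter~II, \S8). As $\ell>n^2+1$, the series converges in~$\fa$, and each of its terms of degree at least~$2$ that involves an element of $\fa^j$ lies in~$\fa^{j+1}$. So $\exp(\fa)$ is a group, and the $\exp(\fa^j)$ form a central filtration whose quotients are identified by the logarithm with $\fa^j/\fa^{j+1}$. The case $j=1$ gives the last assertion.

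The same applies to the subalgebras $\fa_-$, $\fa_0$ and~$\fa_+$. Suppose that $g\equiv g_-g_0g_+$ modulo $\exp(\fa^j)$, with error $\exp(y)$. Since $\fa^j$ is stable under~$S$, we can write $y=y_-+y_0+y_+$ with all three components in~$\fa^j$. Multiplying the three factors by $\exp(y_-)$, $\exp(y_0)$ and $\exp(y_+)$ gives a congruence modulo $\exp(\fa^{j+1})$. The process converges.
\end{proof}

\begin{lemma}\label{lem:FL}
Let $I$ be the inertia group of a finite unramified extension of\/~$\Q_\ell$. Let $\Lambda$ be a stable lattice in a crystalline representation of $I$ with Hodge--Tate weights in $[-h,h]$, where $2h\leq\ell-2$. If $M$ is a subquotient of $\Lambda/\ell\Lambda$ whose Jordan--H\"older factors are all trivial, then $I$ acts trivially on~$M$.
\end{lemma}

\begin{proof}
We use the Fontaine--Laffaille functor over $W(\overline{\F}_\ell)$, for filtrations in a range of length~$2h$. It is exact and fully faithful, and its essential image is closed under subquotients and contains $\Lambda/\ell\Lambda$ (\cite{FL}; see also \cite{BM}, Section~3.1). So $M$ corresponds to an iterated extension of the unit object, killed by~$\ell$. Morphisms are strict, so the filtration of this object has a single jump, at~$0$. The object is therefore a vector space over $\overline{\F}_\ell$ with a bijective Frobenius-semilinear endomorphism. Such a space has a basis of fixed vectors.
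\end{proof}

\subsection{The derived group.}\label{ssec:der}
Let $\ab\colon G\to D$ be the largest quotient of $G$ that is a torus, and put $\fd=X_*(D)\otimes\cO$. For any frame, the kernel of $T\to D$ is a maximal torus of the derived group of $G/\Ru G$. It is connected, so $\ab\colon\ft\to\fd$ is surjective. Let $\ft'$ be the kernel of this map. We claim that
\begin{equation}\label{eq:der}
\ft=\fz\oplus\ft'\qquad\text{and}\qquad\ell\,\ft'\subset\fL .
\end{equation}

\subsubsection{}
Let $\fM\subset\fg$ be the $\cO$-span of the $\log(\gamma)$, where $\gamma\in\Gamma$ has unipotent image in~$\bar\Gamma$. For such $\gamma$ we have $\gamma^\ell\in\Gamma^1$, so $\ell\fM\subset\fL$. Also $\Ad(\gamma)$ is a topologically unipotent automorphism of the lattice~$\fL$, whose rank is at most~$n^2$. Its logarithm $\ad(\log\gamma)$ therefore preserves~$\fL$, and so $[\fM,\fL]\subset\fL$. By \ref{ssec:known}(d)(iii), the image of $\fM$ in $\End(\bar H)\otimes\F$ is the Lie algebra of the derived group of~$\bar G_\F$.

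Let $\alpha$ be a root of $(\bar G,\bar T)$. As $\fM$ is stable under~$S$, we can choose $e\in\fM_\alpha$ and $e'\in\fM_{-\alpha}$ such that $[e,e']$ maps to the coroot vector $d\alpha^\vee(1)\in\Lie(\bar T_\F)$. Write $[e,e']=x_\alpha+y$ with $x_\alpha\in\ft_F$ and $y\in\fu_0$. Comparing eigenvalues on each weight space, we see that $x_\alpha$ lies in~$\ft$ and reduces to $d\alpha^\vee(1)$. After multiplying $e'$ by a unit congruent to~$1$, we may assume that $\alpha(x_\alpha)=2$. Then $(e,x_\alpha,e')$ is an $\mathfrak{sl}_2$-triple modulo the Lie algebra of~$\Ru G$. In particular $x_\alpha\in\ft'$.

\subsubsection{}
We show that $\ell x_\alpha\in\fL$. Consider the operator $\Omega=\ad(e)^2\ad(e')^2$ on~$\fg_\alpha$. Filter $\fg$ so that $\Ru G$ acts trivially on the graded pieces. These are then $\mathfrak{sl}_2$-modules, and $\fg_\alpha$ lies in weight~$2$. On the weight~$2$ space of the simple module of dimension $2j+1$, the operator $\Omega$ acts as $j^2(j+1)^2$. Here $1\leq j<n^2$, so all eigenvalues of $\Omega$ are units. Hence $\Omega$ is an automorphism of~$\fL_\alpha$.

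Since $\ell e\in\fL_\alpha$, there is an $e''\in\fL_{-\alpha}$ with $\ad(e)^2e''=-2\ell e$. Put $x=\ell^{-1}[e,e'']$. Then $[x,e]=2e$, and $x$ is in the image of $\ad(e)$. By Morozov's lemma (\cite{Bourbaki}, Chapter~VIII, \S11, no.~2), $e$ and $x$ belong to an $\mathfrak{sl}_2$-triple. So $x$ is a semisimple element of~$\fg_0$, which means that $x\in\ft_F$. The root spaces of $G/\Ru G$ have dimension~$1$, so $x$ is a multiple of~$x_\alpha$. As $\alpha(x)=2$, we get $x=x_\alpha$. Thus $\ell x_\alpha=[e,e'']\in\fL$.

\subsubsection{}
For $\ell\gg0$, the coroot vectors and $\Lie(\bar Z)$ together span $\Lie(\bar T)$. By Nakayama's lemma, $\ft=\fz+\sum_\alpha\cO x_\alpha$. Hence $\ab\colon\fz\to\fd$ is surjective. By \ref{ssec:known}(d)(ii) these two modules have the same rank, so the map is bijective. It follows that $\ft'=\sum_\alpha\cO x_\alpha$, and \eqref{eq:der} is proved.

\subsection{The abelian quotient.}\label{ssec:ab}
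Let $\log\colon D(\cO)\to\ell\fd$ be the logarithm, extended so that it is zero on torsion. An $\cO$-linear form $\theta\colon\ell\fd\to\F$ gives a homomorphism
\[
\Psi_\theta=\theta\circ\log\circ\,\ab\colon\Gamma\longrightarrow\F .
\]
We claim that \emph{if $\theta\neq0$, then $\Psi_\theta\circ\rho$ is ramified at some place above~$\ell$.}

An embedding $\tau\colon K\to F$ determines a place $v$ above~$\ell$; we write $\tau\mid v$. The corresponding Hodge--Tate decomposition defines a cocharacter $\mu_\tau$ of $G$ over~$\mathbb{C}_\ell$ (see~\cite{Sen}), with weights in $[0,d]$. Put $\nu_\tau=\ab\circ\mu_\tau\in X_*(D)$. Abelian Hodge--Tate representations are locally algebraic (\cite{SerreAb}, Chapter~III). So, with a suitable normalization of the reciprocity map,
\begin{equation}\label{eq:rec}
\log\bigl(\ab\circ\rho(\rec_v u)\bigr)=\sum_{\tau\mid v}\log\tau(u)\cdot\nu_\tau
\qquad\text{for } u\in\cO_{K_v}^\times .
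\end{equation}
A priori this holds only for $u$ near~$1$, but both sides are homomorphisms to a torsion-free group.

Suppose that $\chi\in X^*(D)$ is orthogonal to all~$\nu_\tau$. Then $\log(\chi\circ\ab\circ\rho)$ is an additive $\ell$-adic character that is unramified above~$\ell$, and by class field theory it is zero. As $G$ is connected, $\chi$ is trivial. So the $\nu_\tau$ generate a subgroup of finite index in~$X_*(D)$.

This index is bounded independently of~$\ell$. Indeed, conjugate the $\mu_\tau$ into~$T$ and identify $T$ with~$\TT$. The index is determined by the $\mu_\tau$ and the coroots of $G/\Ru G$. Their weights on $V$ are bounded by $d$ and~$n$, so they range over a fixed finite subset of~$X_*(\TT)$. For $\ell\gg0$, the $\nu_\tau$ therefore span~$\fd$.

Finally, $K_v$ is unramified, so the vectors $(\log\tau(u))_{\tau\mid v}$ span $\prod_{\tau\mid v}\ell\cO$. The elements~\eqref{eq:rec}, for all $v\mid\ell$, thus span~$\ell\fd$. This proves the claim.

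\subsection{The unipotent radical.}\label{ssec:unip}
By~\eqref{eq:der}, the inclusion~\eqref{eq:goal} is equivalent to $\ell\fz\subset\fL$. Suppose that this fails. Choose a non-zero linear form $\kappa\colon\ell\fz\to\F$ that vanishes on $\ell\fz\cap\fL$. Define $\theta\colon\ell\fd\to\F$ by $\theta\circ\ab=\kappa$, and write $\Psi=\Psi_\theta$. None of this depends on a frame. We fix a place $v\mid\ell$ and show that $\Psi\circ\rho$ is unramified at~$v$. This will contradict~\ref{ssec:ab}.

\subsubsection{}
We first choose a frame adapted to~$v$. Let $J\subset\Gamma$ be the image of an inertia group at~$v$. Write $J=J_1\rtimes J_0$, where $J_1$ is pro-$\ell$ and $J_0$ is cyclic of order prime to~$\ell$. By a theorem of Borel and Tits~\cite{BT}, there is a parabolic subgroup $Q\subset\bar G$ over~$\F_\ell$ such that $J_1$ maps into $\Ru Q$ and $J_0$ maps into~$Q$. Choose a maximal torus $\bar T\subset Q$ over~$\F_\ell$ that contains the image of~$J_0$, and let $(S,T)$ be a frame above~$\bar T$. After conjugating $J$ by an element of~$\Gamma^1$, we may assume that $J_0\subset S$.

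Let $P\subset\Gamma$ be the inverse image of $\Ru Q(\F_\ell)$. It is a pro-$\ell$ group that contains $J_1$ and~$\Gamma^1$, and it is normalized by~$S$. Put
\[
\fP=\fL(P),\qquad\fa=\fP+\ell\ft=\fP+\ell\fz .
\]
Since $\ad(\ft)$ preserves~$\fP$, the module $\fa$ is a Lie algebra with $[\fa,\fa]\subset\fP$. It satisfies the hypotheses of Lemma~\ref{lem:bigcell}.

The elements of $\fa_0$ are topologically nilpotent and have their eigenvalues in~$F$. These eigenvalues therefore lie in~$\ell\cO$, so the projection of $\fa_0$ to $\ft_F$ lies in~$\ell\ft$. Hence
\[
\fa_0=\ell\ft\oplus\fn,\qquad\text{where }\fn=\fa\cap\fu_0 .
\]

\subsubsection{}
An element of $P$ whose logarithm lies in $\ell\End(H)$ belongs to~$\Gamma^1$. Hence $\fP\cap\ell\fz=\fL\cap\ell\fz$, and $\kappa$ extends to a linear form $\tilde\kappa$ on $\fa$ that is zero on~$\fP$. We have $\ab(\fa)\subset\ell\fd$, so we can define
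\[
\psi=\theta\circ\ab-\tilde\kappa\colon\fa\longrightarrow\F .
\]
Both terms vanish on $[\fa,\fa]$, on $\fa_\pm$ and on~$\ell\ft'$, because these modules lie in $\fP$ and in the kernel of~$\ab$. The two terms agree on~$\ell\fz$. So $\psi$ vanishes on $[\fa,\fa]$, on $\fa_\pm$ and on~$\ell\ft$. On $J_1$ we have $\psi\circ\log=\Psi$.

Apply Lemma~\ref{lem:bigcell} to the elements of~$J_1$, and recall that $J_0\subset S\subset T(\cO)$ and that $\Psi$ is zero on~$J_0$. We find that every $g\in J$ can be written as
\begin{equation}\label{eq:decomp}
g=u_-\cdot t\cdot u\cdot u_+\qquad\text{with}\quad\Psi(g)=\psi(\log u),
\end{equation}
where $u_\pm\in\exp(\fa_\pm)$, $u\in\exp(\fn)$ and $t\in T(\cO)$. Moreover, $t$ is congruent modulo~$\ell$ to the component of $g$ in~$J_0$.

\subsubsection{}
Next we express $\log(u)$ in terms of the entries of~$g$. Let $\chi_1>\cdots>\chi_m$ be the distinct weights of $T$ on~$V_F$, with multiplicities $n_1,\ldots,n_m$, and write matrices in the corresponding block form. Then $u_-$ and $u_+$ are lower and upper block triangular, with identity blocks on the diagonal. The matrix $u$ is block diagonal, with unipotent blocks~$u_j$.

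Let $A_j(g)$ be the $n_j\times n_j$ matrix whose entry $(r,r')$ is the following minor of~$g$: take all rows and columns of the first $j-1$ blocks, together with row $r$ and column $r'$ of the $j$-th block. These minors do not change if $g$ is multiplied by $u_-^{-1}$ on the left and by $u_+^{-1}$ on the right. Hence
\[
A_j(g)=\lambda_j(t)\,u_j,\qquad\text{where }\lambda_j=n_1\chi_1+\cdots+n_{j-1}\chi_{j-1}+\chi_j .
\]
So $b_j(g)=n_j^{-1}\Tr A_j(g)$ equals $\lambda_j(t)$, and $u_j=A_j(g)/b_j(g)$. Now $\log(u_j)$ is a polynomial of degree less than $n$ in~$u_j$. Put $b=\prod_jb_j^{\,n}$. Then $b(g)$ and the entries of $b(g)\log(u)$ are given by polynomials of degree at most $n^3$ in the entries of~$g$.

The $\cO$-module $\fn$ is free, so $\psi|_\fn$ lifts to a linear form $\fn\to\cO$. Extend this to an $F$-linear form $\phi$ on $\End(V_F)$, and put
\[
f(g)=b(g)\,\phi(\log u).
\]
The coefficients of $f$ may have large denominators, but $b$ and $f$ take values in $\cO$ on~$J$. By~\eqref{eq:decomp}, the reduction $\bar b\colon J\to\F^\times$ is a character, and the reduction of $f$ is $\bar f=\bar b\cdot\Psi$.

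\subsubsection{}
Let $R$ be the module of all functions $J\to\cO$ that are restrictions of polynomials of degree at most $n^3$ on $\End(V_F)$, with coefficients in~$F$. It is free of finite rank over~$\cO$, and $R/\ell R$ embeds into the space of functions $J\to\F$. The inertia group acts on $R$ by right translation. As a representation, $R\otimes F$ is a quotient of a sum of tensor powers $V_F^{\otimes j}$ with $j\leq n^3$. So it is crystalline, with Hodge--Tate weights in $[0,n^3d]$.

For $\gamma\in J$ we have
\[
\gamma\cdot\bar b=\bar b(\gamma)\,\bar b,\qquad
\gamma\cdot\bar f=\bar b(\gamma)\bigl(\bar f+\Psi(\gamma)\,\bar b\bigr).
\]
Let $M\subset R/\ell R$ be the $\F$-span of $\bar b$ and~$\bar f$. The character $\bar b^{-1}$ is a quotient of $R^\vee/\ell R^\vee$. Hence $M\otimes_\F\bar b^{-1}$ is a subquotient of the reduction of $R\otimes_\cO R^\vee$, and all its Jordan--H\"older factors are trivial. For $\ell\geq2n^3d+2$, Lemma~\ref{lem:FL} shows that $J$ acts trivially on it. Thus $\Psi$ is zero on~$J$.

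This is the desired contradiction. So \eqref{eq:goal} holds for every frame, and Theorem~\ref{thm:torus} is proved. \qed

\subsection{}\label{ssec:wbar}
The cocharacter $w$ factors through the torus $T$ of a frame, and so induces a cocharacter $\bar w$ of~$\bar G_\ell$. We have shown that $T(\Z_\ell)\cap\Gamma_\ell$ is the full inverse image of~$\bar S$. Hence, for $\ell\gg0$ and $a\in\Z_\ell^\times$,
\begin{equation}\label{eq:lift}
w(a)\in\Gamma_\ell\quad\Longleftrightarrow\quad\bar w(a\bmod\ell)\in\bar\Gamma_\ell .
\end{equation}

\begin{corollary}\label{cor:A}
Let $X$ be a separated scheme of finite type over a finitely generated extension $k$ of\/~$\Q$. There is an integer $c\geq1$ such that for every $(a_\ell)\in\prod_\ell\Z_\ell^\times$ some $\sigma\in\Gal(\bar k/k)$ acts as the homothety $a_\ell^c$ for all~$\ell$. In particular $c_\ell(X)\leq2c$ for all~$\ell$. The same holds for cohomology with compact supports.
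\end{corollary}

\begin{proof}
Suppose first that we are in the situation of \ref{ssec:notation} and~\ref{ssec:known}. For $\ell\gg0$, the group $\Gamma_\ell$ contains $w(a^{C!})$ for all $a\in\Z_\ell^\times$. For each remaining~$\ell$, Bogomolov's theorem~\cite{Bog} says that $\Gamma_\ell$ is open in $G_\ell(\Q_\ell)$, because $V_\ell$ is Hodge--Tate. So $w^{-1}(\Gamma_\ell)$ is open. We conclude by~\ref{ssec:known}(c).

For general~$X$, the weight filtration is constructed from a smooth hypercovering with a normal crossings compactification (\cite{HodgeIII}, Section~8). This gives a smooth projective $k$-scheme~$Y$, independent of~$\ell$, such that each $\gr^W_j\HH^i(X_{\bar k},\Q_\ell)$ is a subquotient of a sum of spaces $\HH^{j-2m}(Y_{\bar k},\Q_\ell)(-m)$. The same is true with compact supports. We add a copy of $\mathbb{P}^1$ to~$Y$. An element that acts as the homothety $a$ for $Y$ then acts on $\Q_\ell(-1)$ as~$a^2$, and so acts as the homothety $a$ for~$X$.

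Finally, spread $Y$ out over a smooth $\Q$-variety with function field~$k$, and let $X'/K$ be the fibre at a closed point. By smooth and proper base change, the image of $\Gal(\bar K/K)$ on the cohomology of~$X'$, for all $\ell$ together, is a subgroup of the image of $\Gal(\bar k/k)$ on the cohomology of~$Y$. So the result for $X'$ implies the result for~$X$.
\end{proof}

\begin{remark}
Let $X$ be smooth and proper, and let $i\neq2j$. Let $\Lambda$ be the product over all $\ell$ of the torsion-free quotients of $\HH^i\bigl(X_{\bar k},\Z_\ell(j)\bigr)$, and let $k_m/k$ be the extension cut out by $\Lambda/m\Lambda$. Then one non-zero integer annihilates $\HH^q\bigl(\Gal(k_m/k),\Lambda/m\Lambda\bigr)$ for all $m$ and~$q$. Indeed, apply Corollary~\ref{cor:A} to $X\sqcup\mathbb{P}^1$. By Sah's lemma these groups are killed by $a^{c(i-2j)}-1$ for every $a\in\hat\Z^\times$, and these elements generate an open ideal of~$\hat\Z$.
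\end{remark}

\section{The full group of homotheties for a set of primes of density one}\label{sec:density}

\subsection{}
We return to the notation of \ref{ssec:notation} and~\ref{ssec:known}. We assume that $\mathbb{P}^1$ is a component of~$X$, so that the cyclotomic character modulo~$\ell$ factors through~$\bar\Gamma_\ell$. All primes $\ell$ below are large enough for the results of Section~\ref{sec:tori} to apply, and are greater than~$C$. Put $c=C!$. Then $\bar\Gamma_\ell$ contains all $c$-th powers in $\bar G_\ell(\F_\ell)$, and in particular all unipotent elements.

\begin{theorem}\label{thm:density}
We have $w(\Z_\ell^\times)\subset\Gamma_\ell$ for all $\ell$ outside a set of natural density~$0$.
\end{theorem}

\subsection{Frobenius tori.}\label{ssec:frob}
For $v\notin\Sigma$, let $\pi_v\in\GL_n(\Q)$ be a semisimple block diagonal matrix whose $i$-th block has the same characteristic polynomial as $\Fr_v$ on~$\HH^i$. Let $L_v$ be the field generated by its eigenvalues. We call a prime $\ell$ \emph{good for~$v$} if $v\nmid\ell$ and the characteristic polynomial of $\pi_v$ is regular modulo~$\ell$.

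We only consider places $v$ that have a good prime. Such places exist by Lemma~\ref{lem:count} and Chebotarev's theorem. For such a~$v$, the matrix $\pi_v$ is regular by Lemma~\ref{lem:regular}, and all but finitely many primes are good. The torus $T_v=T(\pi_v)$ is defined over $\Q$ and split by~$L_v$. By \ref{ssec:known}(a), $w$ is a cocharacter of~$T_v$, and in every complex embedding
\begin{equation}\label{eq:purity}
|\chi(\pi_v)|^2=q_v^{\langle\chi,w\rangle}\qquad\text{for all }\chi\in X^*(T_v).
\end{equation}

Let $\ell$ be good for~$v$, and let $\bar g\in\bar\Gamma_\ell$ be the semisimple part of $\bar\rho_\ell(\Fr_v)$. By Lemma~\ref{lem:regular}, $\bar T=T(\bar g)$ is a maximal torus of $\bar G_\ell$ and is the reduction of $T_v$ modulo~$\ell$. Under this identification $\pi_v$ reduces to~$\bar g$, and $w$ reduces to~$\bar w$.

Consider the set
\[
Y_v=\bigl\{y\in T_v(\overline{\Q})\bigm|y^c=\pi_v\bigr\}.
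\]
Let $M_v$ be the field obtained from $L_v(\mu_c)$ by adjoining the coordinates of the points of~$Y_v$. It is Galois over~$\Q$, of degree at most $B=n!\,c^{n+1}$. If $\ell$ is good for~$v$, then $M_v$ is unramified at~$\ell$. Reduction at a place above $\ell$ then identifies $Y_v$ with the set of $c$-th roots of $\bar g$ in $\bar T(\overline{\F}_\ell)$, compatibly with the Frobenius substitution.

Let $O_v\subset\Gal(\overline{\Q}/\Q)$ be the set of $\sigma$ such that
\[
\sigma(y)=w(\zeta)\,y\qquad\text{for some $y\in Y_v$ and some primitive $c$-th root of unity $\zeta$.}
\]
It is stable under conjugation, and is a union of cosets of $\Gal(\overline{\Q}/M_v)$.

\begin{lemma}\label{lem:criterion}
If $\ell$ is good for $v$ and the Frobenius substitutions at $\ell$ lie in~$O_v$, then $w(\Z_\ell^\times)\subset\Gamma_\ell$.
\end{lemma}

\begin{proof}
By assumption there is a $y\in\bar T(\overline{\F}_\ell)$ with $y^c=\bar g$ whose image under the Frobenius substitution is $\bar w(\zeta)y$, where $\zeta\in\overline{\F}_\ell^\times$ has order~$c$. Choose $\eta\in\overline{\F}_\ell^\times$ with $\eta^{\ell-1}=\zeta$. Then $a=\eta^c$ lies in~$\F_\ell^\times$, and $t=y\,\bar w(\eta)^{-1}$ lies in $\bar T(\F_\ell)$. So
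\[
\bar w(a)=\bar g\,t^{-c}\in\bar\Gamma_\ell .
\]
If a prime $r$ divides both $c$ and $\ell-1$, then $a^{(\ell-1)/r}=\zeta^{c/r}\neq1$. Hence $a$ generates $\F_\ell^\times$ modulo $c$-th powers. It follows that $\bar w(\F_\ell^\times)\subset\bar\Gamma_\ell$, and we conclude by~\eqref{eq:lift}.
\end{proof}

\begin{proposition}\label{prop:coset}
Let $E/\Q$ be a finite Galois extension. Every coset of $\Gal(\overline{\Q}/E)$ in $\Gal(\overline{\Q}/\Q)$ meets $O_v$ for some~$v$.
\end{proposition}

\begin{proof}
We choose $v$ by imposing conditions at two auxiliary primes.

Let $\ell_0$ be a large prime that has a Frobenius substitution $\sigma_0$ in the given coset. Choose a maximal torus $\bar T_0\subset\bar G_{\ell_0}$ over~$\F_{\ell_0}$. By Lemma~\ref{lem:count} there is a regular element $g_0$ that is a $c$-th power in $\bar T_0(\F_{\ell_0})$. It lies in~$\bar\Gamma_{\ell_0}$.

Next fix a place $v_1$ as in~\ref{ssec:frob}. Let $\ell_1\neq\ell_0$ be a large prime that is good for~$v_1$ and splits completely in $EL_{v_1}(\mu_c)$. Then $\bar G_{\ell_1}$ has a split maximal torus~$\bar T_1$. By the Bruhat decomposition, every element of $\bar G_{\ell_1}(\F_{\ell_1})$ is an element of $\bar T_1(\F_{\ell_1})$ times a product of unipotent elements. The cyclotomic character $\bar\Gamma_{\ell_1}\to\F_{\ell_1}^\times$ is surjective and kills unipotent elements. So some $t\in\bar T_1(\F_{\ell_1})\cap\bar\Gamma_{\ell_1}$ maps to a generator of~$\F_{\ell_1}^\times$. By Lemma~\ref{lem:count} we can multiply $t$ by a $c^2$-th power in $\bar T_1(\F_{\ell_1})$ so that it becomes regular. We obtain a regular element $g_1\in\bar\Gamma_{\ell_1}$, with eigenvalues in~$\F_{\ell_1}$, whose cyclotomic character generates $\F_{\ell_1}^\times$ modulo $c$-th powers.

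By \ref{ssec:known}(c) and Chebotarev's theorem, there is a place $v\notin\Sigma$, prime to $\ell_0\ell_1$, such that $\bar\rho_{\ell_j}(\Fr_v)$ is conjugate to $g_j$ for $j=0,1$. Both primes are good for~$v$. The conditions at $\ell_0$ and $\ell_1$ give the following.
\begin{enumerate}
\item The substitution $\sigma_0$ fixes a point $y\in Y_v$.
\item The prime $\ell_1$ splits completely in $E'=EL_v(\mu_c)$, and $q_v$ has order $c$ in $\F_{\ell_1}^\times/\F_{\ell_1}^{\times c}$.
\end{enumerate}

The group $\Gal(\overline{\Q}/E')$ acts on $Y_v$ by translations, through a homomorphism to
\[
T_v[c]=\Hom\bigl(X^*(T_v),\mu_c\bigr).
\]
By Kummer theory, the image is the annihilator of the group of $\chi$ for which $\chi(\pi_v)$ is a $c$-th power in~$E'$. Let $\chi$ be such a character, say $\chi(\pi_v)=\beta^c$. The field $E'$ is stable under complex conjugation, so \eqref{eq:purity} shows that
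\[
q_v^{\langle\chi,w\rangle}=(\beta\bar\beta)^c
\]
is a $c$-th power in~$E'$. By~(ii), $c$ divides $\langle\chi,w\rangle$. Hence the image contains $w(\zeta)$, for $\zeta$ a primitive $c$-th root of unity.

Choose $\tau\in\Gal(\overline{\Q}/E')$ acting as translation by~$w(\zeta)$. By~(i), $\tau\sigma_0(y)=w(\zeta)y$. So $\tau\sigma_0$ lies both in $O_v$ and in the given coset.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}.}
Let $\mu$ be the Haar probability measure on $\Gal(\overline{\Q}/\Q)$, and let $U$ be the complement of a finite union of sets~$O_v$. By Lemma~\ref{lem:criterion} and Chebotarev's theorem, the set of $\ell$ with $w(\Z_\ell^\times)\not\subset\Gamma_\ell$ has upper density at most~$\mu(U)$.

The set $U$ is a finite union of cosets of $\Gal(\overline{\Q}/E)$ for some finite Galois extension~$E$. By Proposition~\ref{prop:coset}, each of these cosets meets some~$O_v$. The intersection then contains a coset of $\Gal(\overline{\Q}/EM_v)$, which is a subgroup of index at most $B$ in $\Gal(\overline{\Q}/E)$. So by removing finitely many further sets $O_v$ we replace $U$ by a set of measure at most $(1-1/B)\,\mu(U)$. Since $B$ is fixed, repeating this makes $\mu(U)$ arbitrarily small. \qed

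\begin{corollary}\label{cor:B}
Let $X$ be a separated scheme of finite type over a finitely generated extension of\/~$\Q$. Then $c_\ell(X)=1$ for a set of primes $\ell$ of natural density~$1$, and likewise with compact supports. In particular, for every abelian variety $A$ over such a field, the Galois image on $T_\ell(A)$ contains $\Z_\ell^\times$ for a set of primes of density~$1$.
\end{corollary}

\begin{proof}
The proof of Corollary~\ref{cor:A} gives a smooth projective scheme $X'$ over a number field such that every homothety that occurs for $X'$ also occurs for~$X$. Apply Theorem~\ref{thm:density} to~$X'$, after a finite extension of its ground field.
\end{proof}

\begin{remark}
The argument says nothing about an individual prime. It leaves open whether the exceptional set is finite, which for abelian varieties is Lang's conjecture. At the exceptional primes we only have the bound of Corollary~\ref{cor:A}.
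\end{remark}

\section{Congruences between arithmetic local systems}\label{sec:Litt}

\subsection{}
Let $\cC$ be a smooth, geometrically connected curve over a finitely generated extension $k$ of~$\Q$. A continuous representation of $\pi_1(\cC_{\bar k})$ over $\overline{\Q}_\ell$ is \emph{arithmetic} if it is a subquotient of the restriction of a continuous representation of $\pi_1(\cC_{k'})$, for some finite extension $k'/k$.

Let $\rho$ be an irreducible representation of $\pi_1(\cC_{\bar k})$ that arises from geometry. Let $k'/k$ be the finite extension that corresponds to the stabilizer of its isomorphism class. Then $\rho\otimes\rho^\vee$ extends canonically to~$\cC_{k'}$. Litt's \emph{index of homothety} $c(\rho)$ (\cite{Litt}, Definition~5.1.7) is the index in $\Z_\ell^\times$ of the group of $a$ such that some element of $\Gal(\bar k/k')$ acts on $\gr^W_j\HH^1(\cC_{\bar k},\rho\otimes\rho^\vee)$ as~$a^j$ for all~$j$. The following is \cite{Litt}, Theorem~1.1.10, together with the discussion after it.

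\begin{theorem}[Litt]\label{thm:Litt}
Let $\rho\colon\pi_1(\cC_{\bar k})\to\GL_m(\overline{\Q}_\ell)$ arise from geometry and have absolutely irreducible reduction. There is an explicit constant $N\bigl(c(\rho),\ell\bigr)$ such that every semisimple arithmetic representation $\rho'$ of dimension~$m$ with
\[
\Tr(\rho')\equiv\Tr(\rho)\mod\ell^{N(c(\rho),\ell)}
\]
is isomorphic to~$\rho$. This constant tends to $0$ if $\ell\to\infty$ while $c(\rho)$ stays bounded.
\end{theorem}

The last hypothesis is the one for which Litt appeals to the Tate conjecture. We now verify it, and this gives Theorem~D.

\begin{theorem}\label{thm:FM}
Let $f\colon Y\to\cC$ be smooth and projective, and let $i\geq0$. Let $\ell$ range over all primes, and let $\rho$ range over the irreducible constituents of $R^if_*\overline{\Q}_\ell$ on~$\cC_{\bar k}$. Then $c(\rho)$ is bounded. Consequently there are numbers $\varepsilon_\ell\to0$ such that, for $\ell\gg0$, every semisimple arithmetic representation $\rho'$ of the same dimension as~$\rho$ with $\Tr(\rho')\equiv\Tr(\rho)\bmod\ell^{\varepsilon_\ell}$ is isomorphic to~$\rho$.
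\end{theorem}

\begin{proof}
We may assume that $f$ has pure relative dimension~$e$. Let $\VV=R^if_*\overline{\Q}_\ell$, and let $r$ be its rank. By Deligne's theorem (\cite{HodgeII}, 4.2.6), $\VV$ is geometrically semisimple. So the algebra spanned by the geometric monodromy is the product of the algebras $\End(\rho)$ over the distinct constituents~$\rho$. The arithmetic fundamental group permutes these factors. Hence $[k':k]\leq r$, and over $\cC_{k'}$ the local system $\rho\otimes\rho^\vee$ is contained in $\End(\VV)$. Geometrically it is a direct summand, so the inclusion is injective on~$\HH^1$.

Let $g\colon Z=Y\times_\cC Y\to\cC$ be the fibre square. By Poincar\'e duality and the K\"unneth formula, $\End(\VV)$ is a direct summand of $R^{2e}g_*\overline{\Q}_\ell(e)$. Since $\cC$ is a curve, the terms $E_2^{1,q}$ of the Leray spectral sequence of $g$ survive. Therefore $\HH^1(\cC_{\bar k},\rho\otimes\rho^\vee)$ is a subquotient of $\HH^{2e+1}(Z_{\bar k},\overline{\Q}_\ell)(e)$. The weight filtrations are compatible, because they are characterized by the absolute values of Frobenius eigenvalues.

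Let $c$ be the integer that Corollary~\ref{cor:A} gives for $Z\sqcup\mathbb{P}^1$. For $a\in\Z_\ell^\times$, choose $\sigma$ acting as the homothety~$a^c$. Then $\sigma^{r!}$ lies in $\Gal(\bar k/k')$, and acts on $\gr^W_j\HH^1(\cC_{\bar k},\rho\otimes\rho^\vee)$ as $(a^{c\cdot r!})^j$. So $c(\rho)\leq2c\cdot r!$.

It remains to check that $\rho$ has absolutely irreducible reduction for $\ell\gg0$. Embed $\bar k$ into~$\mathbb{C}$. Then $\rho$ is obtained by extension of scalars from one of the finitely many irreducible constituents of $R^if_*\overline{\Q}$ on~$\cC(\mathbb{C})$. Each of these is defined over the ring of $S$-integers of a number field, for a finite set~$S$. By Burnside's theorem its image spans the full matrix algebra, and this remains true modulo almost all primes. Theorem~\ref{thm:Litt} now gives the last assertion.
\end{proof}

\end{document}
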